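# Log canonical strata, sharp Fujita freeness, and the flatness conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fujita-type freeness conjecture of Fujino and Fujino–Liu for semi-log canonical and quasi-log canonical pairs, in every dimension and in its sharp numerical form. The result also holds for log canonical generalized pairs. The proof combines the stratum-by-stratum method of Chen, Liu and Xie with a new existence theorem for log canonical centers of small degree. On toric varieties, induction on these centers proves the subspace flatness conjecture of Kannan–Lovász and Dadush, and shows that Khinchine's flatness constant is linear in the dimension.

## 1. Introduction

We work over $\mathbb C$. Points are closed, and subvarieties are closed and irreducible.

### 1.1. Freeness

**Conjecture 1.1** (Fujino [F15], Fujino–Liu [FL1]). *Let $[X,\omega]$ be a projective quasi-log canonical (qlc) pair, $L$ a Cartier divisor, and $N=L-\omega$. Assume that:*

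- *$N^{\dim X_i}\cdot X_i>(\dim X_i)^{\dim X_i}$ for every positive-dimensional irreducible component $X_i$;*
- *$N^d\cdot Z\ge n_Z^d$ for every other subvariety $Z$ of dimension $d>0$, where $n_Z$ is the least dimension of a component containing $Z$.*

*Then $|L|$ is base point free.*

This includes projective semi-log canonical (slc) pairs, with $\omega=K_X+\Delta$ [F14].

The conjecture was known in dimension at most three [F15, FL1, L2]. In arbitrary dimension, freeness for qlc pairs was known under quadratic bounds of Angehrn–Siu type [AS, L1].

For smooth $X$ of dimension $n$ and an ample Cartier divisor $H$, Han [H] proved that $K_X+mH$ is free for $m\ge 1.78n$. OpenAI [O1] then proved Fujita's original bound $m\ge n+1$. To our knowledge, Conjecture 1.1 was open for $n\ge4$ even for smooth varieties. An announced proof in the smooth case was withdrawn; see [O1, §1].

**Theorem A.** *Conjecture 1.1 is true. More precisely, let $[X,\omega]$ be a projective qlc pair, or let $(X,B,\mathbf M)$ be a projective lc NQC generalized pair and put $\omega=K_X+B+\mathbf M_X$. Let $L$ be a Cartier divisor with $N=L-\omega$ ample. Let $W$ be a minimal stratum through a point $x$, and put $k=\dim W$. If $k>0$, assume that*
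$$N^k\cdot W>k^k,\qquad N^{\dim Z}\cdot Z\ge k^{\dim Z}\quad\text{for all subvarieties } x\in Z\subset W.$$
*Then $x$ is not a base point of $|L|$.*

Here the strata are the qlc strata, respectively the lc centers including $X$ itself.

For example, let $(X,\Delta)$ be a projective slc pair of dimension $n$ with $K_X+\Delta$ Cartier. Then $K_X+\Delta+(n+1)H$ is free for every ample Cartier divisor $H$.

### 1.2. Flatness

Let $K\subset\mathbb R^n$ be a convex body. Its *covering radius* $\mu(K)$ is the least $t$ such that every translate of $tK$ meets $\mathbb Z^n$. A *lattice projection* of rank $d$ is a linear map $\varphi:\mathbb R^n\to\mathbb R^d$ with $\varphi(\mathbb Z^n)=\mathbb Z^d$. Put
$$\mu_{KL}(K)=\sup_{\varphi,\ d\ge1}\operatorname{vol}_d(\varphi K)^{-1/d}.$$
The *lattice width* $w(K)$ is the least length of a rank one lattice projection of $K$. The *flatness constant* $\operatorname{Flt}(n)$ is the supremum of $w(K)$ over bodies without interior lattice points.

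Kannan and Lovász [KL] proved $\mu_{KL}\le\mu\le n\mu_{KL}$, and found simplices with $\mu/\mu_{KL}=1+\frac12+\dots+\frac1n$. The *subspace flatness conjecture*, formulated by Dadush, asserts that $\mu\le O(\log 2n)\,\mu_{KL}$; see [RR, Conjecture 1].

Reis and Rothvoss [RR] obtained the factor $O(\log^3 2n)$ and the bound $\operatorname{Flt}(n)=O(n\log^2 2n)$. The best previous bounds are $O(\log^{3/2}2n)$ and $O(n\sqrt{\log 2n})$, due to Letwin, Reis and Rothvoss [LRR]. In the other direction, $\operatorname{Flt}(n)\ge2n-O(\sqrt n)$ by Mayrhofer, Schade and Weltge [MSW].

**Theorem B.** *Every convex body $K\subset\mathbb R^n$ satisfies:*

1. $\mu(K)\le n\,\sup_{\varphi,\,d\ge1}\big(d!\operatorname{vol}_d(\varphi K)\big)^{-1/d}$;
2. $\mu(K)\le e^2(1+\log n)\,\mu_{KL}(K)$;
3. $\mu(K)\,w(K)\le 8n/\pi$.

*In particular, the subspace flatness conjecture holds, and $\operatorname{Flt}(n)\le 8n/\pi$.*

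Equality holds in (1) for the standard simplex. Parts (2) and (3) have the optimal order of growth.

Part (3) uses Kuperberg's volume product inequality. If one uses instead the symmetric Mahler inequality from the recent preprint [O2], the same proof gives $\operatorname{Flt}(n)\le 2n$, and hence $\operatorname{Flt}(n)=2n-O(\sqrt n)$. Only this refinement depends on [O2].

### 1.3. Method and credit

The organizing idea comes from Chen, Liu and Xie [CLX]: treat one log canonical stratum at a time. By adjunction, the normalization of a stratum is a generalized pair, and Nadel vanishing produces sections on it that vanish along the smaller strata. Such sections descend through a push-out diagram and then lift to $X$.

This reduces Theorem A to a problem at a klt point. For Theorem B we again apply Nadel vanishing and pass inductively to an lc center. There the center is a subtorus, and the lifting is elementary. Both arguments rest on the following result.

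Put $\sigma(r)=\log r-1+1/r$. This function is positive and increasing for $r>1$.

**Theorem C.** *Let $(X,\Delta)$ be a projective pair of dimension $n\ge1$ that is klt at $x$. Let $N$ be an ample $\mathbb Q$-Cartier divisor and let $\beta,\varepsilon>0$. There are an effective divisor $D\sim_{\mathbb R}tN$ and a subvariety $Z\ni x$, of some dimension $0\le d\le n$, such that $(X,\Delta+D)$ is lc at $x$, $Z$ is an lc center of this pair (possibly $X$), and*
$$N^d\cdot Z\le\beta^d,\qquad t\le \frac n\beta+\varepsilon .$$
*Suppose moreover that $\lambda:=(N^n)^{1/n}>\beta$, and that $\alpha>0$ is such that $(X,\Delta+\alpha E)$ is lc at $x$ for all effective $E\sim_{\mathbb Q}N$. Then one can arrange that*
$$t\le \frac n\beta-\frac\alpha2\,\sigma(\lambda/\beta)+\varepsilon .$$

From [O1] we take the idea of minimizing an exponential functional of valuations, and of testing the center at a nearby general point with the Brunn–Minkowski inequality. We do not use any result of [O1]. The new points are these:

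- We sum over all degrees with a geometric weight. This gives a statement for every $\beta$, including the range where the center is not a point.
- We remove a hyperplane from the resulting divisor. This replaces $n+1$ by $n$.
- We prove uniqueness of the minimizing filtration. In the toric case this forces the center to be a subtorus.

Lemma 2.1 is a form of the summation formula for multiplier ideals [T], and its use for uniqueness follows Xu–Zhuang [XZ]. Adapting a basis to an auxiliary divisor follows Abban–Zhuang [AZ]. Ambro–Ito [AI] related lattice width to local positivity on toric varieties. Reducing the rank by a constant factor at each step is the scheme of [RR].

## 2. Preliminaries

A *pair* $(X,\Delta)$ consists of a normal variety and an effective $\mathbb R$-divisor with $K_X+\Delta$ being $\mathbb R$-Cartier. Let $U$ be its klt locus.

*Valuations* are quasi-monomial, and the trivial valuation is allowed. We write $A(v)$ for the log discrepancy of $v$ with respect to $(X,\Delta)$, and $Z(v)\subset X$ for its closed center. Put
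$$\mathcal V_z=\{v: z\in Z(v)\}.$$
For an effective $\mathbb R$-Cartier divisor $D$, the pair $(X,\Delta+D)$ is lc at $z$ if and only if $v(D)\le A(v)$ on $\mathcal V_z$. Its lc centers through $z$ are then the $Z(v)$ with $v\in\mathcal V_z$ and $v(D)=A(v)$.

Let $X$ be projective, let $z\in U$, and let $f=(f_i)_{i\in I}$ be finitely many nonzero sections of fixed line bundles. Define
$$\mathcal P(f,z)=\Big\{a\in\mathbb R_{\ge0}^I:\ \big(X,\Delta+\textstyle\sum a_i\operatorname{div}f_i\big)\text{ is lc at }z\Big\},$$
$$h_{f,z}(\xi)=\sup_{a\in\mathcal P(f,z)}\langle a,\xi\rangle\qquad(\xi\in\mathbb R^I_{\ge0}).$$
The function $h_{f,z}$ is monotone, homogeneous and subadditive. We use three standard facts.

**(S1) Retraction** [JM, BFFU]. Fix a log resolution of $\Delta$ and the $f_i$. Each $v\in\mathcal V_z$ can be replaced by a valuation in $\mathcal V_z$ that is monomial on this resolution, has the same values on the $f_i$, and has no larger log discrepancy. These monomial valuations form finitely many closed simplicial cones. On each cone, $A$ and the $v(f_i)$ are linear, and $A$ is positive away from the origin.

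**(S2) Finiteness.** Only finitely many polyhedra $\mathcal P(f,z)$ occur as $f$ and $z$ vary. Indeed, by generic resolution and Noetherian induction on the parameter space, log resolutions can be chosen so that only finitely many vectors $(A(E),(\operatorname{ord}_Ef_i)_i)$ occur.

**(S3) Openness.** For fixed $a$, the condition that $(X,\Delta+\sum a_i\operatorname{div}f_i)$ be klt at $z$ is open in $(f,z)$. It is constructible by generic resolution. It is open along curves by inversion of adjunction [KM, Theorem 5.50] and Bertini's theorem.

**Lemma 2.1.** *With the convention $\min\emptyset=\infty$,*
$$h_{f,z}(\xi)=\min\{A(v): v\in\mathcal V_z,\ v(f_i)\ge\xi_i\text{ for all }i\}.$$

*Proof.* For such a $v$ and $a\in\mathcal P(f,z)$ we have $\langle a,\xi\rangle\le\sum a_iv(f_i)\le A(v)$. For the converse, work in an affine neighborhood of $z$ and regard the $f_i$ as functions.

Let $\mathfrak a,\mathfrak b$ be nonzero ideals, and let $\mathfrak c$ be a formal product of nonzero ideals with nonnegative exponents. We claim:

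> If $(X,\Delta,\mathfrak c(\mathfrak a+\mathfrak b)^c)$ is klt at $z$, then so is $(X,\Delta,\mathfrak c\,\mathfrak a^\tau\mathfrak b^{c-\tau})$ for some $\tau\in[0,c]$.

Take a log resolution $\pi:Y\to X$ of all these data. The ideals $\mathfrak a+\mathfrak b$, $\mathfrak a$, $\mathfrak b$ define divisors $F$, $F+M_1$, $F+M_2$, where $M_1,M_2$ are effective and disjoint. Let $\Gamma$ be the crepant divisor of the first triple. That of the second is
$$\Gamma_\tau=\Gamma+\tau M_1+(c-\tau)M_2.$$
The set $C_\tau=\pi^{-1}(z)\cap\operatorname{Supp}\Gamma_\tau^{\ge1}$ lies in $M_1\sqcup M_2$. Since $-(K_Y+\Gamma_\tau)$ is $\pi$-nef and $\pi_*\Gamma_\tau\ge0$, this set is connected or empty by the Kollár–Shokurov theorem [KM, Theorem 5.48], whose proof allows real coefficients.

Hence the two closed sets $\{\tau:C_\tau\cap M_j\neq\emptyset\}$, $j=1,2$, are disjoint. The first omits $0$ and the second omits $c$, so they cannot cover $[0,c]$. This proves the claim.

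Now suppose that $h=h_{f,z}(\xi)<\infty$ and that $\xi\ne0$ is rational. Choose a positive integer $k$ with $k/\xi_i\in\mathbb N$ whenever $\xi_i>0$. Put $\mathfrak a=(f_i^{k/\xi_i}:\xi_i>0)$.

If $(X,\Delta,\mathfrak a^{h/k})$ were klt at $z$, the same would hold with some exponent $c>h/k$. Repeated use of the claim would give $\tau_i\ge0$ with sum $c$ such that the numbers $a_i=k\tau_i/\xi_i$ (with $a_i=0$ when $\xi_i=0$) define a point of $\mathcal P(f,z)$. But then $\langle a,\xi\rangle=kc>h$, a contradiction.

So some divisorial $v\in\mathcal V_z$ satisfies $0<A(v)\le(h/k)\,v(\mathfrak a)$. Rescale it so that $v(\mathfrak a)=k$. Then $v(f_i)\ge\xi_i$ and $A(v)\le h$.

For $\xi=0$ use the trivial valuation. For real $\xi$, approximate from below by rational vectors and use compactness of $\{A\le h\}$ in the cones of (S1). ∎

**Lemma 2.2.** *Let $(X,\Delta)$ be a projective pair of positive dimension that is klt at $x$. Let $D\ge0$ be $\mathbb R$-Cartier, and suppose that $(X,\Delta+D)$ is lc at $x$ with lc center $\{x\}$. If $L$ is Cartier and $L-(K_X+\Delta+D)$ is ample, then $L$ has a section that vanishes on $\operatorname{Nklt}(X,\Delta)$ but not at $x$.*

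*Proof.* Let $H_x$ be a general hyperplane section through $x$. Put $\Delta'=\Delta+(1-\delta)D+\eta H_x$ with $0<\delta\ll\eta\ll1$. By Bertini's theorem, $(X,\Delta')$ is klt in a punctured neighborhood of $x$. It is not klt at $x$, because an lc place $v$ of $(X,\Delta+D)$ centered at $x$ now has log discrepancy $\delta v(D)-\eta v(H_x)<0$.

Thus $x$ is an isolated point of the scheme defined by the multiplier ideal $\mathcal J(X,\Delta')$. By Nadel vanishing [F17, §3.4], every section of $L$ on this scheme lifts to $X$. Lift one that generates $L$ at $x$ and is zero elsewhere. ∎

## 3. Proof of Theorem C

The statement is invariant under rescaling $N$, with $\beta,\alpha,t,\varepsilon$ rescaled accordingly. So we assume that $N$ is very ample. Put $R_s=H^0(X,sN)$ and $\lambda=(N^n)^{1/n}$. For fixed $c>0$,
$$\sum_{s\ge0}e^{-cs/m}\dim R_s\sim\lambda^n(m/c)^{n+1}\qquad(m\to\infty).\tag{3.1}$$

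### 3.1. The functional

Let $m\ge1$ be real, let $S$ be a positive integer, and put $q=e^{-\beta/m}$.

A *frame* $f=(f_i)_{i\in I}$ is a union of bases of $R_0,\dots,R_S$. Let $s_i$ be the degree of $f_i$. A frame is *adapted* to $v$ if each subspace $\{g\in R_s:v(g)\ge c\}$, $s\le S$, is spanned by members of the frame. By linear algebra, adapted frames minimize $\sum q^{s_i}e^{-v(f_i)}$, and any two valuations have a common adapted frame.

Using an adapted frame, define
$$G_m(v)=\sum_i q^{s_i}e^{-v(f_i)},\qquad \Psi_m(v)=mA(v)+\log G_m(v),\qquad \Phi_m(z)=\inf_{v\in\mathcal V_z}\Psi_m(v)$$
for $z\in U$. The term of degree zero gives $G_m\ge1$, so $\Phi_m\ge0$. A *minimizer at $z$* is a valuation attaining $\Phi_m(z)$.

Put $\mathcal L(\xi)=\log\sum q^{s_i}e^{-\xi_i}$. Since $\mathcal L$ decreases in each variable, Lemma 2.1 gives
$$\Phi_m(z)=\inf_f\ \inf_{\xi\ge0}\ \big(m\,h_{f,z}(\xi)+\mathcal L(\xi)\big).\tag{3.2}$$

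**Lemma 3.1.**

(a) *Minimizers exist, and $\Phi_m(z)\ge\Phi_m(x)$ for all $z$ in a Euclidean neighborhood of $x$.*

(b) *Let $v$ be a minimizer at $z$, and let $f$ be any adapted frame. Put*
$$p_i=\frac{q^{s_i}e^{-v(f_i)}}{G_m(v)},\qquad D_f=\frac1m\sum_i p_i\operatorname{div}f_i .$$
*Then $(X,\Delta+D_f)$ is lc at $z$, and $v(D_f)=A(v)$.*

(c) *Any two minimizers at $z$ agree on $R_s$ for all $s\le S$.*

*Proof.* (a) For fixed $f$, the inner infimum in (3.2) is the infimum of $mA(v)+\mathcal L((v(f_i))_i)$ over the cones of (S1). This function is continuous and at least $mA(v)$, so the infimum is attained. It depends only on $\mathcal P(f,z)$. By (S2) the outer infimum is attained too, and hence minimizers exist.

Suppose that $z_j\to x$ and $\Phi_m(z_j)<\Phi_m(x)$. Choose frames $f^j$ adapted to minimizers at $z_j$. By Gram–Schmidt we may take them orthonormal for fixed Hermitian products on the $R_s$. After passing to a subsequence, $f^j$ converges to a frame $f$, and $\mathcal P(f^j,z_j)=\mathcal P'$ is constant.

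Every point of $(1-\delta)\mathcal P(f,x)$, for $0<\delta<1$, gives a pair that is klt at $x$. By (S3) it lies in $\mathcal P'$. Therefore $\mathcal P(f,x)\subset\mathcal P'$, and $h_{f,x}\le h_{f^j,z_j}$. Now (3.2) gives $\Phi_m(x)\le\Phi_m(z_j)$, a contradiction.

(b) Let $w\in\mathcal V_z$, and put $\xi=(v(f_i))_i$ and $\zeta=(w(f_i))_i$. By (3.2) and subadditivity,
$$\Phi_m(z)\le mA(v)+\tau mA(w)+\mathcal L(\xi+\tau\zeta)\qquad(\tau\ge0),$$
with equality at $\tau=0$. Differentiating there gives $w(D_f)\le A(w)$. Differentiating $\Psi_m(\tau v)$ at $\tau=1$ gives $v(D_f)=A(v)$.

(c) Let $v,w$ be minimizers, let $f$ be adapted to both, and define $\xi,\zeta$ as above. Evaluating (3.2) at $(\xi+\zeta)/2$ forces equality in the Cauchy–Schwarz inequality
$$\mathcal L\Big(\frac{\xi+\zeta}2\Big)\le\frac{\mathcal L(\xi)+\mathcal L(\zeta)}2.$$
So $\xi_i-\zeta_i$ is independent of $i$. It vanishes in degree zero, hence $\xi=\zeta$. ∎

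From now on we require $S$ to be so large that
$$S\ge\max(1,\beta^n),\qquad \sum_{s\ge S}(n+s)\,q^s(\dim R_s)^2\le\frac1m.\tag{3.3}$$
If (3.3) holds for one value of $m$, it holds for all smaller values. All estimates below for $m\to\infty$ are uniform in $S$ subject to (3.3).

### 3.2. The degree of the center

**Lemma 3.2.** *If $m$ is sufficiently large in terms of $n$ and $\beta$, the center $Z$ of any minimizer $v$ at $x$ satisfies $N^d\cdot Z\le\beta^d$, where $d=\dim Z$.*

*Proof.* Suppose that $N^d\cdot Z>\beta^d$. Then $d\ge1$.

*Step 1: a uniform bound for the Hilbert function.* Put $\delta_d=\lfloor\beta^d\rfloor+1$, so that $\deg Z\ge\delta_d$. Let $h_Z(j)$ be the rank of the restriction map $R_j\to H^0(Z,jN)$.

A general projection maps $Z$ birationally onto a hypersurface of the same degree, unless $Z$ is linear. In either case, for $j\ge\delta_d$,
$$h_Z(j)\ge\sum_{i=0}^{\delta_d-1}\binom{j-i+d}{d}\ge\frac{\delta_d\,(j-\delta_d)^d}{d!}.$$
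Fix $b$ with $\beta<b<\min_{1\le d\le n}\delta_d^{1/d}$. There is then an integer $r>n$, depending only on $n$ and $\beta$, such that
$$\big(d!\,h_Z(r-d)\big)^{1/d}\ge br.\tag{3.4}$$

*Step 2: initial exponents.* Take a log resolution $Y\to X$, with crepant divisor $\Delta_Y$, on which $v$ is monomial for a simple normal crossing divisor containing $\operatorname{Supp}\Delta_Y$. The center $Z_Y$ of $v$ on $Y$ is a component of $E_1\cap\dots\cap E_k$, and $v$ has weights $c_1,\dots,c_k>0$. For trivial $v$ we have $k=0$ and $Z_Y=Y$.

Choose a general point $o\in Z_Y$ whose image $z$ lies in the neighborhood of Lemma 3.1(a). This is possible because $Z_Y$ maps onto $Z\ni x$. Since $v\in\mathcal V_z$, the valuation $v$ is also a minimizer at $z$. By generality, $Z$ is smooth at $z$, the map $Z_Y\to Z$ is smooth at $o$, and $\Delta_Y$ is supported on $E_1+\dots+E_k$ near $o$.

Choose $\ell_0,\dots,\ell_d\in R_1$ with $\ell_0(z)\neq0$ such that the functions $y_j=\ell_j/\ell_0$, $1\le j\le d$, restrict to local coordinates on $Z$ at $z$. Complete them to coordinates $(u_1,\dots,u_{n-d},y_1,\dots,y_d)$ at $o$, with $E_j=\{u_j=0\}$ for $j\le k$. Put $c_j=0$ for $j>k$.

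Order the monomials $u^\gamma y^a$ first by $\langle c,\gamma\rangle$, then by $|a|=\sum a_j$, and then lexicographically. For $0\ne g\in R_s$, let $\operatorname{in}(g)$ be the least exponent in the Taylor series of $g/\ell_0^s$ at $o$. Initial exponents add under multiplication. If $\operatorname{in}(g)=(\gamma,a)$, then $v(g)=\langle c,\gamma\rangle$.

For all $s\ge0$ and $\gamma\in\mathbb N^{n-d}$, put
$$F_{s,\gamma}=\{a\in\mathbb N^d:(\gamma,a)\in\operatorname{in}(R_s\setminus0)\},\qquad \rho_{s,\gamma}=(d!\,|F_{s,\gamma}|)^{1/d}.$$
Choose a frame $f$ whose initial exponents $(\gamma_i,a_i)$ are distinct within each degree. It is adapted to $v$, so
$$G:=G_m(v)=\sum_{s\le S}\sum_\gamma q^se^{-\langle c,\gamma\rangle}|F_{s,\gamma}|.$$
We will estimate in two ways the sum
$$J:=\sum_{s\le S}\sum_\gamma q^se^{-\langle c,\gamma\rangle}|F_{s,\gamma}|\,\rho_{s,\gamma}.$$

*Step 3: an upper bound.* Let $w_\tau\in\mathcal V_z$ be the monomial valuation with weights $c_j$ on the $u_j$ and $\tau$ on each $y_j$. For small $\tau>0$,
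$$w_\tau(f_i)=v(f_i)+\tau|a_i|,\qquad A(w_\tau)=A(v)+\tau d.$$
Lemma 3.1(b), applied at $z$, therefore gives $\sum p_i|a_i|\le md$.

Among subsets of $\mathbb R_{\ge0}^d$ of a given volume, a simplex $\{|a|\le\rho\}$ minimizes $\int|a|$. Applied to $F_{s,\gamma}+[0,1]^d$, this yields
$$\sum_{a\in F_{s,\gamma}}\Big(|a|+\frac d2\Big)\ge\frac d{d+1}\,|F_{s,\gamma}|\,\rho_{s,\gamma}.$$
Summing with the weights $q^se^{-\langle c,\gamma\rangle}$, we get
$$J\le(d+1)\big(m+\tfrac12\big)G.\tag{3.5}$$

*Step 4: a lower bound.* If $g\in R_j$ does not vanish on $Z$, then the restriction of $g/\ell_0^j$ to $Z_Y$ is a nonzero series in $y$ alone. Hence $|F_{j,0}|=h_Z(j)$. Products of the $\ell_i$ show that $F_{d,0}\supset\{0,1\}^d$. Therefore
$$F_{s+r,\gamma}\supset F_{s,\gamma}+F_{r-d,0}+\{0,1\}^d .$$
It follows that $F_{s+r,\gamma}+[0,1]^d$ contains the Minkowski sum of $F_{s,\gamma}+[0,1]^d$ and $F_{r-d,0}+[0,1]^d$.

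By the Brunn–Minkowski inequality and (3.4), $\rho_{s+r,\gamma}\ge\rho_{s,\gamma}+br$ whenever $F_{s,\gamma}\neq\emptyset$. Raising this to the power $d+1$ gives
$$|F_{s+r,\gamma}|\,\rho_{s+r,\gamma}\ge|F_{s,\gamma}|\,\rho_{s,\gamma}+(d+1)\,br\,|F_{s,\gamma}|.$$
This last inequality also holds when $F_{s,\gamma}$ is empty.

Multiply it by $q^se^{-\langle c,\gamma\rangle}$ and sum over $s\le S$ and all $\gamma$. Since $\rho_{s,\gamma}\le n\dim R_s$, condition (3.3) controls the terms of degree greater than $S$. We obtain
$$q^{-r}\Big(J+\frac1m\Big)\ge J+(d+1)\,br\,G .$$
Together with (3.5) and $G\ge1$, this gives
$$br\le\big(e^{\beta r/m}-1\big)\big(m+\tfrac12\big)+\frac{e^{\beta r/m}}m .$$
The right side tends to $\beta r<br$ as $m\to\infty$. This is a contradiction for large $m$. ∎

### 3.3. Removing a hyperplane

Let $v\in\mathcal V_z$, and choose $\ell\in R_1$ with $\ell(z)\ne0$. Then $v(\ell)=0$. So $\ell$ times an adapted basis of $R_{s-1}$ extends to an adapted basis of $R_s$.

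Call a frame built inductively in this way *nested*, and call the elements added at each step *new*. The element of degree zero counts as new. Each member of a nested frame is uniquely of the form $f_i=\ell^{j_i}g_i$ with $g_i$ new.

**Lemma 3.3.** *Let $v$ be a minimizer at $x$, and let $f$ be a nested adapted frame. Put*
$$D=\frac1m\sum_ip_i\operatorname{div}g_i,\qquad t=\frac1m\sum_ip_i(s_i-j_i).$$
*Then $D\sim_{\mathbb R}tN$, the pair $(X,\Delta+D)$ is lc at $x$ with lc center $Z(v)$, and*
$$\beta t\le\frac\beta m\sum_ip_is_i-1+o(1).$$

*Proof.* The divisors $D$ and $D_f$ agree near $x$, so Lemma 3.1(b) applies.

Multiplication by $\ell^j$ is a bijection from the frame elements of degree at most $S-j$ to those with $j_i\ge j$. It multiplies the weights $p_i$ by $q^j$. Hence
$$\sum_ip_ij_i=\sum_ip_i\sum_{j=1}^{S-s_i}q^j=\frac q{1-q}\Big(1-\sum_ip_iq^{S-s_i}\Big)\ge\frac q{1-q}\Big(1-\frac1m\Big).$$
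The last step uses $\sum p_iq^{S-s_i}\le q^S(S+1)\dim R_S$ and (3.3). Finally, $\frac\beta m\cdot\frac q{1-q}\to1$. ∎

**Lemma 3.4.** *Under the additional hypotheses of Theorem C, put $\sigma=\sigma(\lambda/\beta)$. For large $m$, every minimizer $v$ at $x$ satisfies $mA(v)\ge\alpha\beta\sigma/2$.*

*Proof.* Put $\theta=1-\beta/\lambda\in(0,1)$. Choose a smooth point $z\notin\operatorname{Supp}\Delta$ with $\Phi_m(z)\ge\Phi_m(x)$. Let $w=\frac\theta m\operatorname{ord}_z$, so that $mA(w)=n\theta$.

Take a nested frame adapted to $w$, and let $g$ run over its new elements. Since $\beta=(1-\theta)\lambda$, Hölder's inequality gives
$$G_m(w)\le\frac1{1-q}\Big(\sum_ge^{-\lambda\deg g/m}\Big)^{1-\theta}\Big(\sum_ge^{-\operatorname{ord}_zg/m}\Big)^{\theta}.$$

There are $\dim R_s-\dim R_{s-1}$ new elements of degree $s$. By (3.1), the first sum is at most $(1+o(1))m^n$.

The sections $\ell^{S-\deg g}g$ form an adapted basis of $R_S$. So at most $\binom{j+n-1}{n-1}$ of the $g$ have order $j$ at $z$, and the second sum is at most $(1-e^{-1/m})^{-n}\sim m^n$. Therefore
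$$\Phi_m(x)\le\Psi_m(w)\le n\theta+\log(m^{n+1}/\beta)+o(1).$$

Now suppose that $mA(v)<\alpha\beta\sigma/2$. For $0\neq g\in R_s$ we then have $v(g)\le sA(v)/\alpha\le s\beta\sigma/(2m)$. By (3.1) and (3.3),
$$\Phi_m(x)\ge\log G_m(v)\ge\log\frac{\lambda^nm^{n+1}}{\beta^{n+1}}-(n+1)\log\Big(1+\frac\sigma2\Big)-o(1).$$
Comparing the two bounds gives $n\sigma\le(n+1)\log(1+\sigma/2)+o(1)$. This fails for large $m$, because $(n+1)\log(1+\sigma/2)<n\sigma$. ∎

### 3.4. Choosing the scale

Fix $\eta>0$ and a large number $m_0$. The trivial valuation and (3.1) give
$$0\le\Phi_m(x)\le(n+1)\log m+C,$$
with $C$ independent of $m\ge1$ and $S$. Choose $m_1>m_0$ with
$$(n+1+\eta)\log(m_1/m_0)>(n+1)\log m_1+C.$$
Then fix $S$ satisfying (3.3) for $m_1$.

The function $m\mapsto\Phi_m(x)$ is nondecreasing. So it is differentiable almost everywhere, and the integral of its derivative over $[m_0,m_1]$ is at most $\Phi_{m_1}(x)-\Phi_{m_0}(x)$. Hence at some point of differentiability $m\in(m_0,m_1)$,
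$$m\,\partial_m\Phi_m(x)\le n+1+\eta.$$

Let $v$ be a minimizer at $x$ for this $m$. The function $m'\mapsto\Psi_{m'}(v)-\Phi_{m'}(x)$ is nonnegative and vanishes at $m$, so its derivative there is zero. Thus
$$mA(v)+\frac\beta m\sum_ip_is_i=m\,\partial_m\Psi_m(v)\le n+1+\eta .$$
If $m_0$ is large enough, the divisor $D$ of Lemma 3.3 therefore satisfies
$$\beta t\le n+2\eta-mA(v).$$
Take $\eta=\beta\varepsilon/2$. Lemma 3.2 and $A(v)\ge0$ give the first assertion of Theorem C. Lemma 3.4 gives the second. ∎

## 4. Proof of Theorem A

We first treat a single normalized stratum.

**Proposition 4.1.** *Let $V$ be a normal projective variety of dimension $k\ge1$, and let $\pi:Y\to V$ be a projective resolution. Suppose that*
$$K_Y+B_Y+M_Y\sim_{\mathbb R}\pi^*(L-N),$$
*where $B_Y$ has simple normal crossing support, $\pi_*B_Y\ge0$, $M_Y$ is nef, $L$ is Cartier, and $N$ is an ample $\mathbb R$-Cartier divisor. Put $\Sigma=\pi(\operatorname{Supp}B_Y^{\ge1})$ and let $x\notin\Sigma$.*

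*If $N^k>k^k$ and $N^{\dim Z}\cdot Z\ge k^{\dim Z}$ for all subvarieties $Z\ni x$, then $L$ has a section that vanishes on $\Sigma$ but not at $x$.*

*Proof.* Let $A_Y$ be the log discrepancy function of $(Y,0)$. Since $x\notin\Sigma$ and $B_Y$ has simple normal crossing support, there is $c>0$ with
$$A_Y(v)-v(B_Y)\ge2c\,A_Y(v)\qquad(v\in\mathcal V_x).$$
We also use the standard estimate [Laz, Proposition 9.5.13]
$$v(C)\le A_Y(v)\max_{y\in Y}\operatorname{mult}_yC\tag{4.1}$$
for effective $\mathbb R$-divisors $C$ on $Y$.

For $0<\delta<1$, choose a $\mathbb Q$-Cartier divisor $N_\delta$ such that both $N-N_\delta$ and $N_\delta-(1-\delta)N$ are ample. The divisor $M_Y+\pi^*(N-N_\delta)$ is nef and big. By Kodaira's lemma, it is $\mathbb R$-linearly equivalent to an ample divisor plus an arbitrarily small multiple of a fixed effective divisor. So it is $\mathbb R$-linearly equivalent to an effective divisor $C$ of multiplicity at most $c$ at every point.

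Put $\Delta=\pi_*(B_Y+C)\ge0$. Then
$$K_V+\Delta\sim_{\mathbb R}L-N_\delta,\qquad \pi^*(K_V+\Delta)=K_Y+B_Y+C.$$
By (4.1), $A_{V,\Delta}\ge cA_Y$ on $\mathcal V_x$. Thus $(V,\Delta)$ is klt at $x$. Also $\Sigma\subset\operatorname{Nklt}(V,\Delta)$.

Fix a very ample divisor $H$ on $Y$. For effective $E\sim_{\mathbb Q}N_\delta$, all multiplicities of $\pi^*E$ are at most $\pi^*N\cdot H^{k-1}$. By (4.1), the number
$$\alpha=c/(\pi^*N\cdot H^{k-1})$$
satisfies the hypothesis of Theorem C. It does not depend on $\delta$.

Apply Theorem C to $(V,\Delta)$ and $N_\delta$, with $\beta=(1-\delta)k$. Every subvariety $Z\ni x$ of dimension $d>0$ has $N_\delta^d\cdot Z>\beta^d$. So we obtain $D\sim_{\mathbb R}tN_\delta$ with lc center $\{x\}$ and
$$t\le\frac1{1-\delta}-\frac\alpha2\,\sigma\Big(\frac{(N^k)^{1/k}}k\Big)+\varepsilon .$$
For small $\delta$ and $\varepsilon$ this gives $t<1$. Then $L-(K_V+\Delta+D)\sim_{\mathbb R}(1-t)N_\delta$ is ample, and Lemma 2.2 provides the section. ∎

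Now let $X,\omega,L,x,W$ be as in Theorem A. Let $W'$ be the union of the strata strictly contained in $W$, so that $x\notin W'$. Let $\nu:V\to W$ be the normalization, and put $\Sigma=\nu^{-1}(W')$ with the reduced structure. We use the following known facts.

**(i) Adjunction.** If $\dim W>0$, there are $\pi,B_Y,M_Y$ as in Proposition 4.1 with $K_Y+B_Y+M_Y\sim_{\mathbb R}\pi^*\nu^*\omega$ and $\pi(\operatorname{Supp}B_Y^{\ge1})=\Sigma$.

**(ii) Descent.** The variety $W\setminus W'$ is normal, and $\nu_*\mathcal I_\Sigma=\mathcal I_{W'}\subset\mathcal O_W$.

**(iii) Lifting.** The restriction map $H^0(X,L)\to H^0(W,L|_W)$ is surjective.

For generalized pairs, (i) is [CLX, Lemma 2.11] and (iii) is [CLX, Theorem 1.1(3)]. The unions $W'\subset W$ are adjacent in the sense of that paper. So (ii) follows from [CLX, Lemma 2.12] and its proof, which give the push-out sequence
$$0\to\mathcal O_W\to\nu_*\mathcal O_V\oplus\mathcal O_{W'}\to\nu_*\mathcal O_\Sigma\to0 .$$

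For qlc pairs, [F17, Theorems 6.3.5 and 6.3.11] show that $W$ is qlc, that $W\setminus W'$ is normal, and that (iii) holds. By [FL2, Theorem 1.1], $V$ is qlc, the union of its qlc centers is $\Sigma$, and the equality in (ii) holds. Then (i) is the structure theorem [F22, Theorem 1.7]. See also [L2, §2].

*Proof of Theorem A.* If $k=0$, use (iii). If $k>0$, then $\nu$ is an isomorphism near $x$, so the numerical hypotheses pass to $V$. By (i) and Proposition 4.1, $\nu^*L$ has a section that vanishes on $\Sigma$ but not at $x$. By (ii) it descends to $W$, and by (iii) it lifts to $X$.

It remains to deduce Conjecture 1.1. Its hypotheses imply that $N$ is ample, by the Nakai–Moishezon criterion for real divisors [Laz, Theorem 2.3.18]. An intersection of strata is a union of strata [F17, Theorem 6.3.11]. So every component of $X$ through $x$ contains $W$, and hence $n_Z\ge k$ whenever $x\in Z\subsetneq W$.

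Finally, let $k>0$. If $W$ is a component, then $N^k\cdot W>k^k$ by assumption. Otherwise $n_W>k$, and the same inequality follows. ∎

## 5. Proof of Theorem B

Write $\operatorname{Newt}(g)$ for the Newton polytope of a Laurent polynomial $g$.

**Lemma 5.1.** *Let $T'$ be a torus of positive dimension with character lattice $\Lambda$. Let $g_i$ be nonzero Laurent polynomials on $T'$, and let $a_i\ge0$. Suppose that $(T',\sum a_i\operatorname{div}g_i)$ is lc at the identity with lc center $\{1\}$. Then every translate of $Q=\sum a_i\operatorname{Newt}(g_i)$ in $\Lambda_{\mathbb R}$ meets $\Lambda$.*

*Proof.* Choose a smooth projective toric variety $X\supset T'$ such that the support function of each $\operatorname{Newt}(g_i)$ is linear on the cones of its fan. Let $u$ run over the primitive ray generators, with invariant divisors $D_u$. For a polytope $C$ whose support function is linear on the cones, put
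$$D_C=-\sum_u\Big(\min_{y\in C}\langle y,u\rangle\Big)D_u.$$
This is additive in $C$. The closure $\overline D$ of $\sum a_i\operatorname{div}g_i$ satisfies $\overline D\sim_{\mathbb R}D_Q$.

Let $P_0$ be the polytope of an ample divisor. For $y\in\Lambda_{\mathbb R}$ and $\delta>0$, put
$$C=y+Q+\delta P_0,\qquad \Delta=\lceil D_C\rceil-D_C,\qquad L=\lceil D_C\rceil-\sum_uD_u .$$
Since $K_X=-\sum D_u$, the divisor $L-(K_X+\Delta+\overline D)\sim_{\mathbb R}\delta D_{P_0}$ is ample. By Lemma 2.2, $H^0(X,L)\ne0$.

So some character $\chi\in\Lambda$ satisfies $\operatorname{div}\chi+L\ge0$. As $L\le D_C$, this implies $\chi\in C$. Let $\delta\to0$ and use the discreteness of $\Lambda$. ∎

**Proposition 5.2.** *Let $P\subset\mathbb R^n$ be a full-dimensional rational polytope, and let $\beta,\varepsilon>0$. There is a lattice projection $\varphi$, of some rank $0\le d\le n$, such that*
$$d!\operatorname{vol}_d(\varphi P)\le\beta^d,\qquad \mu(P)\le\frac n\beta+\varepsilon+\mu(\varphi P).$$
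*For $d=0$ we set $\operatorname{vol}_0=1$ and $\mu(\varphi P)=0$.*

*Proof.* After rescaling $P,\beta,\varepsilon$, we may assume that $P$ is a very ample lattice polytope. Let $(X,N)$ be the associated polarized toric variety, with torus $T$ and reduced toric boundary $\Delta$. Then $K_X+\Delta\sim0$, the klt locus is $T$, and $R_s$ is the space of Laurent polynomials supported in $sP$.

Run the proof of Theorem C at $x=1$. It produces $m$, $S$, and a minimizer $v$ whose center $Z$ has dimension $d$ and degree at most $\beta^d\le S$.

*The center is the closure of a subtorus.* Translation by $T$ preserves $A$ and the spaces $R_s$, so it preserves $\Psi_m$. In particular $\Phi_m$ is constant on $T$. For $z\in T_0:=Z\cap T$, both $v$ and its translate $z\cdot v$ are therefore minimizers at $z$. By Lemma 3.1(c), they agree on $R_s$ for all $s\le S$.

Consequently, the same elements of $R_S$ vanish on $Z$ and on $zZ$. A projective variety of degree at most $S$ is cut out set-theoretically by forms of degree $S$. Hence $zZ=Z$.

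Thus $T_0$ is an irreducible closed subgroup of $T$, that is, a subtorus. Restriction of characters to $T_0$ gives a lattice projection $\varphi$ of rank $d$. By the degree formula for toric varieties,
$$d!\operatorname{vol}_d(\varphi P)=N^d\cdot Z\le\beta^d .$$
If $d=n$, the inequality for $\mu(P)$ is trivial. So assume that $d<n$.

*The divisor can be chosen invariant.* We have just shown that the filtrations defined by $v$ on $R_0,\dots,R_S$ are $T_0$-invariant. Take $\ell$ to be a monomial, and build the nested frame separately in each $T_0$-weight space. Then each new element has the form
$$g_i=\chi_i\,g_i',\qquad \chi_i\text{ a monomial},\quad g_i'\in\mathbb C[\Lambda],\quad \Lambda=\mathbb Z^n\cap\ker\varphi.$$

Put $a_i=p_i/m$ and $T'=T/T_0$. Under a splitting $T\cong T_0\times T'$, the divisor $D|_T$ of Lemma 3.3 is the pullback of $D'=\sum a_i\operatorname{div}g_i'$. Since $(T,D|_T)$ is lc at $1$ with lc center $T_0$, the pair $(T',D')$ is lc at $1$ with lc center $\{1\}$.

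By Lemma 5.1, every translate of $Q=\sum a_i\operatorname{Newt}(g_i')$ in $\Lambda_{\mathbb R}$ meets $\Lambda$. Moreover, for some $y_0\in\mathbb R^n$,
$$y_0+Q=\sum_ia_i\operatorname{Newt}(g_i)\subset tP,\qquad t\le\frac n\beta+\varepsilon .$$

*Lifting a lattice point.* Let $y\in\mathbb R^n$ and put $\mu'=\mu(\varphi P)$. Choose $y_1\in\mu'P$ with $\varphi(y+y_0+y_1)\in\mathbb Z^d$. Then $y+y_0+y_1\in\mathbb Z^n+\Lambda_{\mathbb R}$, so the set $y+y_1+y_0+Q$ meets $\mathbb Z^n$. This set lies in $y+(\mu'+t)P$. Hence $\mu(P)\le\mu'+t$. ∎

*Proof of Theorem B.* Both sides of (1) and (2) are translation invariant, monotone under inclusion, and homogeneous of degree $-1$. By approximation, it suffices to prove these two inequalities for rational polytopes $P$.

(1) Apply Proposition 5.2 with
$$0<\beta<\inf_{\varphi,\,d\ge1}\big(d!\operatorname{vol}_d(\varphi P)\big)^{1/d}.$$
The resulting projection must have rank zero, so $\mu(P)\le n/\beta+\varepsilon$. Let $\varepsilon\to0$, and let $\beta$ tend to the infimum.

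(2) We show by induction on $n$ that $\mu_{KL}(P)\le1$ implies $\mu(P)\le e^2(1+\log n)$. Apply Proposition 5.2 with $\beta=n/e^2$. If $d=0$, then $\mu(P)\le e^2+\varepsilon$. If $d\ge1$, then
$$(d/e)^d<d!\le d!\operatorname{vol}_d(\varphi P)\le(n/e^2)^d,$$
so $d<n/e$. A composite of lattice projections is a lattice projection, so $\mu_{KL}(\varphi P)\le1$. By induction,
$$\mu(P)\le e^2+\varepsilon+e^2(1+\log d)\le e^2(1+\log n)+\varepsilon .$$
Let $\varepsilon\to0$.

(3) Suppose that $\kappa>0$ is such that, in every dimension $d$, every origin-symmetric convex body $C$ satisfies
$$\operatorname{vol}(C)\operatorname{vol}(C^\circ)\ge\kappa^d/d!.$$
Kuperberg's theorem [Ku] allows $\kappa=\pi$. The symmetric Mahler inequality [O2] allows $\kappa=4$.

Let $\varphi$ have rank $d\ge1$. Put $w=w(K)$ and $C=\varphi K-\varphi K$. Since $w(\varphi K)\ge w$, the body $wC^\circ$ has no nonzero interior lattice point. Minkowski's theorem gives $w^d\operatorname{vol}(C^\circ)\le2^d$. The Rogers–Shephard inequality [RS] gives
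$$\operatorname{vol}(C)\le\binom{2d}d\operatorname{vol}(\varphi K)\le4^d\operatorname{vol}(\varphi K).$$
Combining these three inequalities, we find
$$d!\operatorname{vol}_d(\varphi K)\ge(\kappa w/8)^d .$$
By (1), $\mu(K)\,w(K)\le8n/\kappa$.

Finally, for $t<1$ some translate of $tK$ lies in the interior of $K$. So a body without interior lattice points has $\mu(K)\ge1$, and therefore $\operatorname{Flt}(n)\le8n/\kappa$. ∎

## References

- [AI] F. Ambro, A. Ito, *Successive minima of line bundles*, Adv. Math. 365 (2020).
- [AS] U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles*, Invent. Math. 122 (1995).
- [AZ] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, Forum Math. Pi 10 (2022).
- [BFFU] S. Boucksom, T. de Fernex, C. Favre, S. Urbinati, *Valuation spaces and multiplier ideals on singular varieties*, in Recent Advances in Algebraic Geometry, Cambridge, 2015.
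- [CLX] B. Chen, J. Liu, L. Xie, *Vanishing theorems for generalized pairs*, arXiv preprint, May 2023.
- [F14] O. Fujino, *Fundamental theorems for semi log canonical pairs*, Algebr. Geom. 1 (2014).
- [F15] O. Fujino, *Effective basepoint-free theorem for semi-log canonical surfaces*, arXiv:1509.07268.
- [F17] O. Fujino, *Foundations of the Minimal Model Program*, MSJ Memoirs 35, 2017.
- [F22] O. Fujino, *Fundamental properties of basic slc-trivial fibrations I*, Publ. RIMS 58 (2022).
- [FL1] O. Fujino, H. Liu, *Fujita-type freeness for quasi-log canonical curves and surfaces*, arXiv:1804.11141.
- [FL2] O. Fujino, H. Liu, *On normalization of quasi-log canonical pairs*, Proc. Japan Acad. Ser. A 94 (2018).
- [H] J. Han, *A linear bound for Fujita's freeness conjecture*, arXiv:2609.01574.
- [JM] M. Jonsson, M. Mustață, *Valuations and asymptotic invariants for sequences of ideals*, Ann. Inst. Fourier 62 (2012).
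- [KL] R. Kannan, L. Lovász, *Covering minima and lattice-point-free convex bodies*, Ann. of Math. 128 (1988).
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [Ku] G. Kuperberg, *From the Mahler conjecture to Gauss linking integrals*, Geom. Funct. Anal. 18 (2008).
- [L1] H. Liu, *The Angehrn–Siu type effective freeness for quasi-log canonical pairs*, arXiv:1601.01028.
- [L2] H. Liu, *Fujita-type freeness for quasi-log canonical threefolds*, arXiv:1902.08581.
- [Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
- [LRR] B. Letwin, V. Reis, T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.
- [MSW] L. Mayrhofer, J. Schade, S. Weltge, *Lattice-free simplices with lattice width $2d-o(d)$*, arXiv:2111.08483.
- [O1] OpenAI, *Fujita's freeness conjecture*, preprint, 23 September 2026, github.com/openai/math.
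- [O2] OpenAI, *The symmetric Mahler conjecture and its equality cases*, preprint, 22 September 2026, github.com/openai/math.
- [RR] V. Reis, T. Rothvoss, *The subspace flatness conjecture and faster integer programming*, arXiv:2303.14605.
- [RS] C. A. Rogers, G. C. Shephard, *The difference body of a convex body*, Arch. Math. 8 (1957).
- [T] S. Takagi, *Formulas for multiplier ideals on singular varieties*, Amer. J. Math. 128 (2006).
- [XZ] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).
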